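\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}

\title{On repetitions in the digits of $e$ and of other values of $E$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the expansion of $e$ in any integer base contains at least $c\,n\log\log n$ distinct blocks of length $n$, for every $n\geq 3$, where $c>0$ is an effectively computable absolute constant. A bound of the same form holds for every real transcendental number that is algebraic over the ring of values of $E$-functions. It comes from a theorem limiting the total amount of repetition among the digits. That theorem also shows that these expansions are produced neither by deterministic pushdown automata nor by morphisms with exponential growth, and it bounds their Lempel--Ziv complexity from below.
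\end{abstract}

\maketitle

\section{Introduction}

The digits of $e$ are easy to compute and look random, but very little has been proved about them. Like the other irrational exponential periods of Kontsevich and Zagier \cite{KZ}, the number $e$ is expected to be normal in every base. Progress towards this expectation is usually measured by counting blocks of digits.

Let $\xi$ be an irrational real number and $b\geq 2$ an integer. Write
$$
\xi-\lfloor\xi\rfloor=\sum_{i\geq 1}a_ib^{-i},\qquad a_i\in\{0,\ldots,b-1\},
$$
and let $p(\xi,b,n)$ be the number of distinct blocks of length $n$ in the word ${\bf a}=a_1a_2\cdots$. Normality would give $p(\xi,b,n)=b^n$. Irrationality alone gives $p(\xi,b,n)\geq n+1$, by a theorem of Morse and Hedlund \cite{MH}.

\medskip

For algebraic numbers, the work of Ferenczi and Mauduit \cite{FM} was strengthened by Adamczewski and Bugeaud \cite{AB} as follows.

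\medskip

\noindent{\bf\itshape Theorem AB.} --- {\it If $\xi$ is an algebraic irrational number, then $p(\xi,b,n)/n$ tends to infinity.}

\medskip

This statement gives no rate. Bugeaud and Evertse \cite{BE} obtained $p(\xi,b,n)\geq n(\log n)^\eta$ for infinitely many $n$ when $\eta<1/11$, and Stephan \cite{St} extended the range to $\eta<1/2$.

\medskip

The first result about $e$ is due to Adamczewski \cite{Ad}.

\medskip

\noindent{\bf\itshape Theorem A.} --- {\it If $\xi$ has irrationality exponent $2$, and in particular if $\xi=e$, then $p(\xi,b,n)-n$ tends to infinity.}

\medskip

Under the same hypothesis, Bugeaud and Kim \cite{BK1,BK2} showed that $\liminf p(\xi,b,n)/n\geq 8/7$, and Bugeaud, Kaneko and Kim \cite{BKK} that $\limsup p(\xi,b,n)/n\geq 4/3$. Fischler and Rivoal \cite{FR2} verified the hypothesis for all irrational values at rational points of $E$-functions with rational coefficients. For $\pi$, Yu \cite{Yu} recently obtained $\limsup p(\pi,b,n)/n\geq 2$. The irrationality exponent cannot lead beyond linear bounds: as noted in \cite{Ad}, the number $\sum 2^{-2^j}$ has exponent $2$ and linear complexity. That paper ends by asking for a proof that no finite automaton produces the decimal expansion of $e$.

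\medskip

We use instead the differential equation behind $e$. An {\it $E$-function} is a series $\sum c_tx^t/t!$ with algebraic coefficients that satisfies a linear differential equation over $\overline\Q(x)$ and has the following growth property. For some constant $K$ and all $t$, the conjugates of $c_t$ have modulus at most $K^{t+1}$, and $c_0,\ldots,c_t$ have a common denominator at most $K^{t+1}$. Let ${\bf E}$ be the ring of values of $E$-functions at algebraic points. Our main result is an explicit superlinear bound, valid for all lengths and all bases.

\begin{theo}\label{main}
Let $\xi$ be a real transcendental number that is algebraic over ${\bf E}$. There is a constant $c=c(\xi)>0$ such that
\begin{equation}\label{bound}
p(\xi,b,n)\geq c\,n\log\log n
\end{equation}
for all integers $b\geq 2$ and $n\geq 3$.
\end{theo}

\begin{coro}\label{e}
The number $e$ satisfies (\ref{bound}), with an effectively computable constant $c$.
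\end{coro}

By the classical theorems of Lindemann and Siegel (see \cite{Sh}), Theorem \ref{main} also applies to
$$
e^{\alpha},\quad \sin\alpha,\quad \tan\alpha,\quad \tanh\alpha,\quad J_0(\alpha),\quad J_1(\alpha)/J_0(\alpha)
$$
for every nonzero real algebraic $\alpha$. It applies as well to numbers such as $e+\sqrt2$ and $\sqrt{1+e}$. No hypothesis on the irrationality exponent is made.

\medskip

Theorem \ref{main} follows from a finer statement. A {\it repetition} in ${\bf a}$ is a triple $(s,t,\ell)$ of positive integers such that $s+\ell\leq t$ and $a_{s+i}=a_{t+i}$ for $1\leq i\leq\ell$. It occupies the two intervals $(s,s+\ell]$ and $(t,t+\ell]$, and its {\it weight} is $\ell/t$. Repetitions are {\it disjoint} if the intervals they occupy are pairwise disjoint.

\begin{theo}\label{rep}
Let $\xi$ be as in Theorem \ref{main}. There is a constant $C=C(\xi)$, and for each integer $D\geq 2$ a constant $c_D=c_D(\xi)>0$, with the following property. In every base and for every integer $N\geq 3$, any family of at most $c_D\log\log N$ disjoint repetitions lying in $(N,DN]$ has total weight at most $C$.
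\end{theo}

The trivial bound for the total weight has order $\log D$. The point is that $C$ does not depend on $D$.

\medskip

We give two further applications. Adamczewski, Cassaigne and Le Gonidec \cite{ACL} proved the next statement for algebraic irrational numbers, and we use their definitions. Finite automata are a special case, so the question of \cite{Ad} is covered.

\begin{coro}\label{machines}
Let $\xi$ be as in Theorem \ref{main}. No integer base expansion of $\xi$ is generated by a deterministic pushdown automaton or by a morphism with exponential growth.
\end{coro}

Let $z(\xi,b,L)$ be the {\it Lempel--Ziv complexity} of $a_1\cdots a_L$. This is the least number of factors in a factorization of that word in which each factor is a single letter or has an occurrence starting further to the left.

\begin{coro}\label{LZ}
Let $\xi$ be as in Theorem \ref{main}. There is $c=c(\xi)>0$ such that, for all $b$ and all large $L$,
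$$
z(\xi,b,L)\geq c\log L\,\log\log L.
$$
A bound of the same form holds for the number of digit changes, and for the number of nonzero digits, among the first $L$ digits of $\xi$.
\end{coro}

The proof treats blocks of digits and powers of $b$ as independent variables, as in Mahler's method (see \cite{AF}). A repetition saves one block. We show that a sufficient saving allows the construction of an auxiliary function of Siegel's type \cite{Sh} that takes an impossibly small nonzero rational value. The zero estimate is a variant of Shidlovskii's lemma, which we prove directly because the dimension varies. Evaluating at a rational point a function built from the differential system is an idea also found in the graded Pad\'e approximants of \cite{Ch,FR2}. The only deep result we use is Andr\'e's theorem on $E$-operators \cite{An}. The Subspace Theorem plays no role.

\section{Repetitions and presentations}\label{words}

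We first check that a word with few distinct blocks has many disjoint repetitions.

\begin{prop}\label{many}
Let $J\geq 1$, $D=2^J$ and $2\leq n\leq N/4$ be integers. Assume that $a_{N+1}\cdots a_{DN}$ has fewer than $N/2$ distinct blocks of length $n$. Then $(N,DN]$ contains a family of at most $DN/n$ disjoint repetitions with total weight at least $J/96$.
\end{prop}

\begin{proof}
Put $\ell=\lfloor n/2\rfloor\geq n/3$, and fix $N'=2^jN$ with $0\leq j<J$. Suppose that $k<N'/(16n)$ disjoint repetitions of length $\ell$ have been chosen in $(N',2N']$. The number of intervals $(s,s+n]\subset(N',2N']$ that avoid them is at least $N'-n-4kn\geq N/2$. Two of these intervals, say $(s,s+n]$ and $(s+d,s+d+n]$ with $d\geq1$, therefore carry the same block.

If $d\geq\ell$, we add the repetition $(s,s+d,\ell)$. Otherwise the two intervals cover $(s,s+d+n]$, on which ${\bf a}$ has period $d$. We then add $(s,s+d',\ell)$, where $d'$ is the multiple of $d$ in $[\ell,\ell+d)$. This is possible because $d'+\ell\leq d+n$.

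We obtain in this way $\lceil N'/(16n)\rceil$ disjoint repetitions in $(N',2N']$. Each has weight at least $n/(6N')$, so their total weight is at least $1/96$. Taking all $j$ together gives at most $DN/(16n)+J\leq DN/n$ repetitions.
\end{proof}

The next lemma comes from \cite{ACL}. We recall the short arguments.

\begin{lem}\label{acl}
Let ${\bf a}$ be generated by a deterministic pushdown automaton or by a morphism with exponential growth. Then there are $\varepsilon>0$ and prefixes $U_jV_jU_j'V_j$ of ${\bf a}$, of lengths $L_j\to\infty$, such that $|V_j|\geq\varepsilon L_j$ and $L_{j+1}\leq L_j/\varepsilon$.
\end{lem}

\begin{proof}
A pushdown automaton reads the base-$k$ expansion of $i$ from the left, and outputs $a_i$ as a function of its final state and top stack symbol. As in \cite{ACL}, we may assume that moves reading no input shorten the stack. Among the integers with at least $r$ digits, choose one, $v_r$, whose final stack is shortest. Whatever digits are appended to $v_r$, the stack never becomes shorter. The subsequent outputs thus depend only on the appended digits and on the state and top symbol reached by $v_r$. Two distinct integers $v,v'$ among the $v_r$ share this state and symbol. Then $a_{k^jv+i}=a_{k^jv'+i}$ for all $j$ and $0\leq i<k^j$, which gives the prefixes.

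Now let ${\bf a}$ be the image under a coding of the fixed point $\mathtt aW\sigma(W)\sigma^2(W)\cdots$ of a nonerasing morphism $\sigma$, with $\sigma(\mathtt a)=\mathtt aW$ and all letters occurring. For each letter $\mathtt c$, the length $|\sigma^j(\mathtt c)|$ has exact order $j^d\theta^j$ for some $d$ and $\theta$ (see \cite{SS}). The letter $\mathtt a$ has the maximal order, and its $\theta$ exceeds $1$. Since $|\sigma^j(\mathtt a)|=1+\sum_{i<j}|\sigma^i(W)|$, the word $W$ has the maximal order too. Hence every $\sigma^i(W)$ contains a letter of maximal order, and the fixed point has a prefix $U\mathtt cU'\mathtt c$ with $\mathtt c$ such a letter. We apply $\sigma^j$ and the coding to this prefix.
\end{proof}

We now turn repetitions into an algebraic description of the digits. Fix integers $N\geq 3$ and $D\geq 2$. A {\it presentation of size $m\geq1$} of the window $(N,DN]$ consists of
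\begin{itemize}
\item rational numbers $z_1,\ldots,z_m$ and integers $\beta_i\geq\alpha_i\geq N/(4D)$ such that
$$
|z_i|\leq b^{-\alpha_i}\quad\text{and}\quad b^{\beta_i}z_i\in\Z;
$$
\item a sum $G$ of at most $m$ monomials of degree $1$ or $2$ in $X_1,\ldots,X_m$ such that
$$
\sum_{N<i\leq DN}a_ib^{-i}=G(z_1,\ldots,z_m).
$$
\end{itemize}
Its {\it cost} is $\Pi=\prod_{i=1}^m\beta_i/\alpha_i$. Taking the whole window as $z_1$ gives a presentation of cost $D$.

\begin{lem}\label{present}
Let $N\geq 12D$. If $(N,DN]$ contains $k\geq1$ disjoint repetitions of total weight $\omega$, then it has a presentation of size at most $6k$ and cost at most $De^{-\omega/4}$.
\end{lem}

\begin{proof}
The repetitions leave at most $2k+1$ unoccupied intervals $(\alpha,\beta]$. To each we attach the number $\sum_{\alpha<i\leq\beta}a_ib^{-i}$, with exponents $\alpha$ and $\beta$.

Put $w=\lceil N/(4D)\rceil\leq N/(3D)$. To a repetition $(s,t,\ell)$ we attach the three numbers
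$$
z=b^{w}\sum_{s<i\leq s+\ell}a_ib^{-i},\qquad z'=b^{-w},\qquad z''=b^{-(w+t-s)}.
$$
The exponents of $z$ are $s-w$ and $s+\ell-w$. For $z'$ and $z''$ we take $\alpha=\beta$. The two occupied intervals contribute $zz'+zz''$, so we have a presentation of size at most $5k+1$.

The product of the ratios of the endpoints, over all occupied and unoccupied intervals, is $D$. Therefore
$$
\log\frac D\Pi=\sum_{(s,t,\ell)}\Big(\log\Big(1+\frac\ell t\Big)+\log\Big(1+\frac\ell s\Big)-\log\Big(1+\frac\ell{s-w}\Big)\Big).
$$
We have $\ell\leq t\leq Ds$ and $w\leq s/(3D)\leq s/6$. Each summand is thus at least
$$
\frac{\ell\log 2}t-\frac{\ell w}{s(s-w)}\geq\Big(\log 2-\frac25\Big)\frac\ell t\geq\frac\ell{4t}.\qedhere
$$
\end{proof}

\section{The differential system}\label{system}

From now on, $\xi$ is as in Theorem \ref{main}. We subtract its integer part and assume that $0<\xi<1$. Let $\cE$ be the ring of $E$-functions with rational coefficients. It contains $\Q[x]$ and is stable under differentiation. We use the principal branches of $\log x$ and $x^\nu$.

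\medskip

\noindent{\bf\itshape Andr\'e's theorem.} --- {\it Let $f_1,\ldots,f_k\in\cE$. There is a system ${\bf y}'=B{\bf y}$, with $B\in M_r(\Q[x,x^{-1}])$, that has a solution in $\cE^r$ with $f_1,\ldots,f_k$ among its components. It has a fundamental matrix $H(x)x^{\Delta}$, where $H\in M_r(\cE)$ and $\Delta\in M_r(\Q)$ is triangular.}

\medskip

Indeed, by \cite[\S4]{An} (see also \cite[Theorem 5]{FR1}), each $f_i$ is annihilated by an operator over $\Q$ with no singularity outside $0$ and $\infty$. That operator has a basis of solutions $(F_1,\ldots,F_\nu)x^{\Delta_i}$, with $F_j\in\cE$ and $\Delta_i$ rational and triangular. We take the direct sum of the companion systems, and subtract an integer scalar matrix from $\Delta$ to clear the poles of $H$ at $0$.

\medskip

The following lemma contains everything we need to know about $\xi$. Its essential feature is the factor $1/D$ in the size of $I$.

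\begin{lem}\label{structure}
There is an integer $C_0=C_0(\xi)\geq1$ such that, for every $D\geq 1$, the following objects exist.
\begin{enumerate}
\item[(a)] Functions $\phi_1,\ldots,\phi_\mu\in\Q[[x-1]]$, holomorphic for $|x-1|<1$ and linearly independent over $\Q(x)$, with $\phi_i(1)\in\Z$. We put $\cL_\Z=\bigoplus\Z[x]\phi_i$ and $\cL=\bigoplus\Q[x]\phi_i$.
\item[(b)] A polynomial $u\in x\Z[x]$, with $u(1)\neq0$, such that the derivation $\partial=u\,d/dx$ maps $\cL_\Z$ into itself.
\item[(c)] A set $I$ with $|I|\leq C_0\mu/D$, and for each $\iota\in I$ a function $\psi_\iota$ holomorphic for $|x-1|<1$ and a $\Q[x]$-linear map $\phi\mapsto\phi^\iota(x,Y)$ from $\cL$ to $\cE[Y]$. These satisfy $\deg_Y\phi^\iota\leq C_0D$ and
\begin{align}
\phi(x)&=\sum_{\iota\in I}\psi_\iota(x)\,\phi^\iota(x,\xi),\label{dec}\\
(\partial\phi)^\iota&=\partial(\phi^\iota)+\sum_{\iota'\in I}v_{\iota,\iota'}\,\phi^{\iota'},\label{der}
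\end{align}
where the $v_{\iota,\iota'}\in\Q[x]$ do not depend on $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f$ is an $E$-function and $\alpha$ is algebraic, then $f(\alpha x)$ is a $\overline\Q$-linear combination of elements of $\cE$. So $\xi$ is algebraic over $\Q(f_1(1),\ldots,f_k(1))$ for some $f_i\in\cE$, to which we apply Andr\'e's theorem. The entries of $x^\Delta$ lie in $\Q[x^{\pm1/q},\log x]$ for some $q\geq1$, and have degree less than $r$ in $\log x$. The solution containing the $f_i$ is $Hx^\Delta{\bf c}$ for a constant vector ${\bf c}$, which is rational because all the expansions at $0$ are. Put
$$
\Gamma=H(1)^{-1},\qquad U=Hx^\Delta\Gamma.
$$
Then $\xi$ is algebraic over the field $\Q(\Gamma)=\Q(H(1))$, whose transcendence degree we call $d$. Since $U(1)$ is the identity, the entries of $U$ lie in $\Q[[x-1]]$.

\smallskip

{\it The functions $\phi_i$.} Let $\cO$ be the localization of $\Q[x]$ at $x=1$. Consider the $\cO$-module generated by the monomials of degree at most $D$ in $\log x$ and the entries of $U$. It is free and stable under $d/dx$. As $\cO$ is local, a basis $\phi_1,\ldots,\phi_\mu$ can be chosen among the monomials. Then (a) holds, and clearing denominators gives (b).

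Some $d$ entries of $H$ have algebraically independent values at $1$. These entries are algebraically independent over $\C(x)$. Otherwise they would satisfy a relation over $\Q[x]$, their Taylor coefficients being rational, and we could remove the factors $x-1$ and set $x=1$. Moreover, $\log x$ is transcendental over the field of meromorphic functions on $\C$. Hence the field
$$
\C(x^{1/q},U,\log x)=\C(x^{1/q},H,\log x)
$$
has transcendence degree at least $d+1$ over $\C(x)$. It follows that
\begin{equation}\label{mu}
\mu\geq\binom{D+d+1}{d+1}\geq\frac{D^{d+1}}{(d+1)!}.
\end{equation}

{\it The decomposition.} Since $\xi$ is transcendental, the field $\Q(\Gamma,\xi)$ has a transcendence basis $\xi,\theta_2,\ldots,\theta_d$. Choose a basis $\omega_1=1,\ldots,\omega_{d'}$ of this field over $\Q(\xi,\theta)$. Let $\lambda\in\Q[\xi,\theta]$ be a common denominator for the matrices of multiplication by the entries of $\Gamma$. Let $d_0$ bound the degrees of $\lambda$ and of the numerators. Every monomial of degree at most $D$ in the entries of $\Gamma$ is then a $\Q$-linear combination of numbers $\eta\,\xi^l$. Here $0\leq l\leq d_0D$, and $\eta$ runs through the set of products
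$$
\lambda^{-D}\,\omega_j\,\theta_2^{e_2}\cdots\theta_d^{e_d},\qquad 0\leq e_i\leq d_0D.
$$
The numbers $\eta\,\xi^l$ are linearly independent over $\Q$.

Let $I$ be the set of triples $\iota=(\eta,j,k)$ with $0\leq j<q$ and $0\leq k\leq rD$. Put $\psi_\iota=\eta\,x^{j/q-\nu}(\log x)^k$, where $\nu$ is an integer that is large in terms of $D$. Expanding $U=Hx^\Delta\Gamma$ shows that each $\phi_i$, and so each $\phi\in\cL$, has an expression (\ref{dec}) with $\phi^\iota\in\cE[Y]$ of degree at most $d_0D$.

This expression is unique. Indeed, the functions $x^{j/q}(\log x)^k$ are linearly independent over the entire functions, and the $\eta\,\xi^l$ are linearly independent over $\Q[[x]]$. Uniqueness gives the $\Q[x]$-linearity. It also gives (\ref{der}), because $x\psi_\iota'$ is a $\Q$-linear combination of the $\psi_{\iota'}$ and $x$ divides $u$. Finally,
$$
|I|=d'(d_0D+1)^{d-1}q(rD+1),
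$$
and comparison with (\ref{mu}) provides $C_0$.
\end{proof}

\section{The cost of a presentation}\label{cost}

We can now prove that a presentation of small size is never much cheaper than the trivial one. Set $C_1=240\,C_0(C_0+1)$.

\begin{prop}\label{key}
For every $D\geq2$ there is a constant $C_2=C_2(\xi,D)$ with the following property. If, in some base, the window $(N,DN]$ has a presentation of size $m$ and cost $\Pi\leq D/C_1$, then $\log\log N\leq C_2\,m$.
\end{prop}

\begin{proof}
We use the objects that Lemma \ref{structure} attaches to $D$. Implied constants depend only on $\xi$ and $D$, and not on $b$. Since $m\geq1$, we may assume that $N$ is large. Put $T=DN$ and complete the presentation by
$$
z_0=\sum_{i\leq N}a_ib^{-i},\quad\alpha_0=0,\quad\beta_0=N,\qquad\quad
z_{m+1}=\sum_{i>T}a_ib^{-i},\quad\alpha_{m+1}=T.
$$
With $\bX=(X_0,\ldots,X_{m+1})$ and $F=X_0+G+X_{m+1}$, we have
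$$
F(z_0,\ldots,z_{m+1})=\xi,\qquad |z_i|\leq b^{-\alpha_i}\quad(0\leq i\leq m+1).
$$

\medskip

\noindent{\it Step 1: choice of the monomials.}
For real $W$, let $\cC(W)$ be the set of $\gamma\in\N^{m+2}$ such that
$$
\gamma_0<D,\qquad\gamma_{m+1}=0,\qquad\beta\cdot\gamma:=\sum_{i\leq m}\beta_i\gamma_i\leq W.
$$
For $\delta\in\N^{m+2}$ with $\delta_0<(C_0+1)D$, put
$$
\rho_\delta(W)=\max\Big(0,\Big\lceil\frac{W+T-\alpha\cdot\delta}T\Big\rceil\Big).
$$
Only such $\delta$ are considered below. We claim that some $W\in[0,(2m+6)T]$ satisfies
\begin{equation}\label{count}
\sum_\delta\rho_\delta(W)\leq40\,(C_0+1)\,\Pi\,|\cC(W)|.
\end{equation}

For $t>0$ we have $\int_{\mathbb R}|\cC(W)|e^{-W/t}\,dW=tZ(t)$, where
$$
Z(t)=\sum_{0\leq j<D}e^{-jN/t}\ \prod_{i=1}^m\big(1-e^{-\beta_i/t}\big)^{-1}.
$$
For $t=T$ and $t=2T$, the sum over $j$ lies between $D/e$ and $D$. So $Z(2T)\leq e\,2^mZ(T)$, and
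$$
\int_{(2m+6)T}^\infty|\cC(W)|e^{-W/T}\,dW\leq e^{-m-3}\,2TZ(2T)\leq\tfrac12TZ(T).
$$
As $\cC(W)$ is empty for $W<0$, the integral over $[0,(2m+6)T]$ is at least $\frac12TZ(T)$.

On the other hand, $\int_0^\infty\lceil v\rceil e^{-v}dv=(1-e^{-1})^{-1}$. Summing geometric series, we get
\begin{align*}
\int_{\mathbb R}\sum_\delta\rho_\delta(W)\,e^{-W/T}\,dW
&=\frac{e\,(C_0+1)DT}{(1-e^{-1})^2}\prod_{i=1}^m\big(1-e^{-\alpha_i/T}\big)^{-1}\\
&\leq20\,(C_0+1)\,\Pi\,TZ(T).
\end{align*}
Here we used $(1-e^{-\beta_i/T})/(1-e^{-\alpha_i/T})\leq\beta_i/\alpha_i$, which holds by concavity. Comparing the two integrals proves the claim.

Fix such a $W$, drop it from the notation, and put $g=\mu|\cC|\geq1$. Note that $\rho_\delta\leq2m+7$. Since $\beta_i\geq T/(4D^2)$, every $\gamma\in\cC$ has total degree $|\gamma|=O(m)$. There are $e^{O(m)}$ monomials of degree $O(m)$ in $m+2$ variables. In particular,
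\begin{equation}\label{g}
g=e^{O(m)}.
\end{equation}

\medskip

\noindent{\it Step 2: the auxiliary function.}
Let $h$ be the least positive integer with $h^{6h}\geq b^T$. As $N$ is large,
\begin{equation}\label{h}
h^{5h}\leq b^T\leq h^{6h},\qquad\log h\geq\tfrac12\log N.
\end{equation}
Consider the polynomials $P=\sum_{\gamma\in\cC}P_\gamma\bX^\gamma$ with $P_\gamma\in\cL$. They form a free $\Q[x]$-module of rank $g$, with basis $\phi_i\bX^\gamma$. The {\it degree} of $P$ is the largest degree of its coordinates in this basis. Define $R_\delta^\iota\in\cE$ by
\begin{equation}\label{R}
\sum_{\gamma\in\cC}P_\gamma^\iota\big(x,F(\bX)\big)\,\bX^\gamma=\sum_\delta R_\delta^\iota(x)\,\bX^\delta.
\end{equation}
The exponents $\delta$ that occur satisfy $\delta_0<(C_0+1)D$ and $|\delta|=O(m)$. We call $P$ {\it admissible} if every $R_\delta^\iota$ vanishes at $x=0$ to order at least
$$
S_\delta=6h\rho_\delta=O(mh).
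$$
The admissible $P$ form a $\Q[x]$-module. It is stable under $\partial$, by (\ref{der}) and because $x$ divides $u$. Also, $P$ is admissible as soon as $(x-1)P$ is.

By (\ref{count}), the number of linear conditions expressing admissibility is
$$
|I|\sum_\delta S_\delta\leq\frac{C_0\mu}D\cdot6h\cdot40\,(C_0+1)\,\Pi\,|\cC|=\frac{C_1\Pi}D\,gh\leq gh.
$$
Hence the least degree $n_0$ of a nonzero admissible polynomial is at most $h$. Put
$$
n_1=\lceil h/g\rceil,\qquad n=n_0+n_1\leq2h.
$$
Multiplying by $1,x,\ldots,x^{n_1}$, we see that the admissible polynomials of degree at most $n$ form a space of dimension greater than $h/g$. We look for one of the form
$$
P=\sum_{\gamma\in\cC}\ \sum_{i=1}^\mu\ \sum_{j=0}^nc_{\gamma,i,j}\,\frac{x^j}{j!}\,\phi_i\,\bX^\gamma,\qquad c_{\gamma,i,j}\in\Z.
$$

The coefficients of the $\phi_i^\iota$ form a fixed finite subset of $\cE$. For $l\leq C_0D$, the coefficients of $F^l$ are nonnegative integers with sum $e^{O(m)}$. The coefficient of $x^t/t!$ in $(x^j/j!)f(x)$ is $\binom tjf^{(t-j)}(0)$. Therefore the coefficient of $x^t/t!$ in $R_\delta^\iota$ is a linear form in the $c_{\gamma,i,j}$ whose coefficients have modulus $e^{O(m+t)}$ and a common denominator $e^{O(t+1)}$. Our equations thus have integer coefficients of size $e^{O(mh)}$. There are at most $3gh$ unknowns, and the rank falls short of their number by more than $h/g$. Siegel's lemma, applied to a maximal independent set of equations, gives a nonzero admissible $P$ with
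$$
\max|c_{\gamma,i,j}|\leq e^{O(g^2mh)}.
$$

We fix this $P$. For $K>0$ and an integer $S\geq0$,
$$
\sum_{t\geq S}\frac{K^t}{t!}\leq\frac{e^KK^S}{S!}\leq e^{K+h}K^Sh^{-S}.
$$
By (\ref{h}) we also have $h^{S_\delta}\geq b^{T\rho_\delta}\geq b^{W+T-\alpha\cdot\delta}$. It follows that
\begin{equation}\label{small}
|R_\delta^\iota(x)|\leq e^{O(g^2mh)}\,b^{\alpha\cdot\delta-W-T}\qquad(|x|\leq3/2).
\end{equation}

\medskip

\noindent{\it Step 3: a zero estimate.}
Let $\Lambda(P)=\sum\lambda_\gamma P_\gamma$ be a linear form with rational coefficients $\lambda_\gamma$, and assume that $y=\Lambda(P)$ is not zero. We claim that its order of vanishing $M$ at $x=1$ satisfies
\begin{equation}\label{zero}
M\leq h+O(g^2).
\end{equation}

Let $\cV$ be the $\Q(x)$-space spanned by the $\partial^jP$, $j\geq0$, and let $\varrho\leq g$ be its dimension. Then $P,\ldots,\partial^{\varrho-1}P$ is a basis of $\cV$. These polynomials are admissible and have degree at most $n+O(g)$. Let $\cV_1$ be the set of elements of $\cV$ with coordinates in $\cO$, the localization of $\Q[x]$ at $x=1$. It is a free $\cO$-module of rank $\varrho$ containing every $\partial^jP$.

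We may assume that $k=M-\varrho$ is positive. Since $u(1)\neq0$, the series $\Lambda(\partial^MP)=\partial^My$ is a unit of $\Q[[x-1]]$. So $\Lambda$ induces a surjection
$$
\cV_1/(x-1)^k\cV_1\longrightarrow\Q[[x-1]]/(x-1)^k,
$$
whose kernel has dimension $(\varrho-1)k$ over $\Q$. For $j<\varrho$, the series $\partial^jy$ vanishes to order $M-j>k$. The kernel therefore contains the class of every combination
$$
P^*=\sum_{j<\varrho}Q_j\,\partial^jP,\qquad Q_j\in\Q[x].
$$
The combinations with $\deg Q_j\leq k-k/\varrho$ form a space of dimension greater than $(\varrho-1)k$. Some nonzero $P^*$ among them thus lies in $(x-1)^k\cV_1$. Then $P^*/(x-1)^k$ has polynomial coordinates, is admissible, and has degree at most $n+O(g)-k/g$. The minimality of $n_0$ gives $k\leq gn_1+O(g^2)$, which proves (\ref{zero}).

If the error term in (\ref{zero}) exceeds $h$, then $\log h=O(m)$ by (\ref{g}), and the proposition follows from (\ref{h}). We may therefore assume that $M\leq2h$ for every such $y$.

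\medskip

\noindent{\it Step 4: a small nonzero rational number.}
Make the change of variables $X_i=z_i+b^{-\alpha_i}Z_i$ for $0\leq i\leq m+1$, and write $[\bZ^\epsilon]$ for the coefficient of $\bZ^\epsilon$. Recall that $P$ does not involve $X_{m+1}$, and that $z_0,\ldots,z_m$ are rational. Hence each
$$
y_\epsilon=[\bZ^\epsilon]P=\sum_{\gamma\in\cC}P_\gamma\cdot[\bZ^\epsilon]\bX^\gamma
$$
is a rational linear form in the $P_\gamma$. Since $P\neq0$, we can choose $\epsilon$ of least total degree such that $y=y_\epsilon$ is not zero. Let $M\leq2h$ be the order of $y$ at $x=1$.

For $\gamma\in\cC$, the number $[\bZ^\epsilon]\bX^\gamma$ lies in $b^{-\beta\cdot\gamma}\Z$. So $n!\,b^{\lfloor W\rfloor}y\in\cL_\Z$. By parts (a) and (b) of Lemma \ref{structure},
$$
n!\,b^{\lfloor W\rfloor}(\partial^My)(1)=n!\,b^{\lfloor W\rfloor}u(1)^My^{(M)}(1)
$$
is an integer. It is not zero, and hence
\begin{equation}\label{lower}
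|y^{(M)}(1)|\geq e^{-O(h)}\,b^{-W}/n!\,.
\end{equation}

We now bound $y$ from above. By linearity, the left-hand side of (\ref{R}) equals $\sum_{\epsilon'}y_{\epsilon'}^\iota(x,F)\,\bZ^{\epsilon'}$. The terms with $|\epsilon'|<|\epsilon|$ vanish. As a polynomial in $\bZ$, $F$ has constant term $\xi$. The coefficient of $\bZ^\epsilon$ in (\ref{R}) is therefore $y^\iota(x,\xi)$, and (\ref{dec}) gives
$$
y(x)=\sum_{\iota\in I}\psi_\iota(x)\sum_\delta R_\delta^\iota(x)\cdot[\bZ^\epsilon]\bX^\delta.
$$
This sum has $e^{O(m)}$ terms, and $\big|[\bZ^\epsilon]\bX^\delta\big|\leq2^{|\delta|}b^{-\alpha\cdot\delta}$ with $|\delta|=O(m)$. By (\ref{small}) and Cauchy's inequality on the circle $|x-1|=1/2$,
$$
|y^{(M)}(1)|\leq M!\,e^{O(g^2mh)}\,b^{-W-T}.
$$
We compare this with (\ref{lower}), using (\ref{h}) and $n!\,M!\leq(2h)^{4h}$:
$$
h^{5h}\leq b^T\leq h^{4h}e^{O(g^2mh)}.
$$
Thus $\log h=O(g^2m)=e^{O(m)}$, and $\log\log N=O(m)$ by (\ref{h}).
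\end{proof}

The results of the introduction follow quickly.

\begin{proof}[Proof of Theorem \ref{rep}]
Take $C=4\log C_1$. Let $N\geq12D$, and suppose that $k$ disjoint repetitions in $(N,DN]$ have total weight greater than $C$. Lemma \ref{present} gives a presentation of size at most $6k$ and cost at most $D/C_1$. By Proposition \ref{key}, $\log\log N\leq6C_2k$. It suffices to choose $c_D<1/(6C_2)$ so small that $c_D\log\log(12D)<1$, which also disposes of the case $N<12D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $J>96C$, and put $D=2^J$ and $c'=c_D/D$. Proposition \ref{many} and Theorem \ref{rep} give the following.

\smallskip

\noindent$(*)$ {\it If $2\leq n\leq N/4$ and $N/n\leq c'\log\log N$, then $a_{N+1}\cdots a_{DN}$ has at least $N/2$ distinct blocks of length $n$.}

\smallskip

For $n$ beyond a bound depending only on $\xi$, we can take $N=\lfloor c'n\log\log n\rfloor$. This proves (\ref{bound}) for such $n$. The remaining values are covered by $p(\xi,b,n)\geq n+1$, after decreasing $c$.
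\end{proof}

\begin{proof}[Proof of Corollary \ref{e}]
For $\xi=e-2$ the data of Lemma \ref{structure} are explicit. The $\phi_i$ are the functions $e^{j(x-1)}(\log x)^k$ with $j+k\leq D$, and $u=x$. The $\psi_\iota$ are the functions $e^{-D}(\log x)^k$ with $k\leq D$. The decomposition (\ref{dec}) reads
$$
e^{j(x-1)}(\log x)^k=e^{-D}(\log x)^k\cdot e^{jx}(\xi+2)^{D-j}.
$$
All later constants are computed from these data by elementary estimates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{machines}]
Otherwise we have the prefixes of Lemma \ref{acl}. For large $j$, the last $\lfloor|V_j|/2\rfloor$ letters of the two copies of $V_j$ form a repetition of weight at least $\varepsilon/3$ lying in $(\varepsilon L_j/2,L_j]$. Fix an integer $k>3C/\varepsilon$. Starting from any large $j_1$, we can choose $j_2,\ldots,j_k$ such that
$$
2L_{j_i}/\varepsilon\leq L_{j_{i+1}}\leq2L_{j_i}/\varepsilon^2.
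$$
The corresponding $k$ repetitions are disjoint and have total weight greater than $C$. They lie in a window $(N,DN]$, where $D$ depends only on $\varepsilon$ and $k$, while $N$ is as large as we wish. This contradicts Theorem \ref{rep}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LZ}]
Fix a factorization of $a_1\cdots a_L$ as in the definition of $z(\xi,b,L)$. Let $N\leq L/D$ be large, and apply $(*)$ with $n=\lceil N/(c'\log\log N)\rceil$. At least $N/4$ of the blocks obtained have their leftmost occurrence inside $(N/4,DN]$. A leftmost occurrence cannot lie within one factor, so it contains the last letter of some factor. Each letter belongs to at most $n$ intervals of length $n$. Hence at least $N/(4n)\geq(c'/8)\log\log N$ factors end in $(N/4,DN]$.

These intervals are disjoint when $N$ runs through the powers of $4D$ between $\sqrt L$ and $L/D$. Summing over them gives the bound for $z(\xi,b,L)$. Finally, a word made of $k$ runs of equal letters has Lempel--Ziv complexity at most $2k$, and has at least $(k-1)/2$ nonzero letters.
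\end{proof}

\section{Comments}

\begin{rem}
Statement $(*)$ is more precise than Theorem \ref{main}. For large $n$, the blocks counted in (\ref{bound}) are already found among the first $O(n\log\log n)$ digits. For a prefix of that length, the bound is optimal up to the constant.
\end{rem}

\begin{rem}
The two logarithms have different origins. One comes from the number $g=e^{O(m)}$ of monomials. The other comes from Siegel's method, which gains $h\log h$ and loses a multiple of $h$. We remain very far from normality, and even a bound $n^{1+\varepsilon}$ seems to require a different idea.
\end{rem}

\begin{rem}
The transcendence of $\xi$ is what produces the factor $1/D$ in Lemma \ref{structure}, so the proof says nothing about algebraic numbers. Nor does it reach $\pi$, $\log2$ or $\zeta(3)$, which are not expected to be algebraic over ${\bf E}$.
\end{rem}

\begin{rem}
Theorem \ref{rep} excludes clusters of repetitions, but not an isolated repetition of moderate weight. In particular, it does not determine the Diophantine exponent used in \cite{Ad}. This is the supremum of the $\rho$ for which ${\bf a}$ has arbitrarily long prefixes $UV^w$ with $|UV^w|\geq\rho\,|UV|$. We leave the following question open.

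\medskip

\noindent{\bf\itshape Problem.} --- {\it Is the Diophantine exponent of the decimal expansion of $e$ equal to $1$?}
\end{rem}

\end{document}
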